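# The Four Colour Theorem holds on every surface up to O(g) vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of Euler genus $g$ becomes 4-colourable after deleting $O(g)$ vertices. This answers Albertson's four-colour problem from 1981. We also prove that every bridgeless cubic graph of Euler genus $g$ becomes 3-edge-colourable after deleting $O(g)$ edges. Both bounds are optimal up to the constant, and neither assumes anything about the width of the embedding.

## 1. Introduction

How much of the Four Color Theorem (4CT) [2, 17] survives on a higher surface?

**Vertex colourings.** Thomassen [20] proved that a graph on a fixed surface is 5-colourable if all its noncontractible cycles are long enough. Fisk [5] showed that four colours need not suffice. Albertson [1] asked the following; see also [11, Problem 3.3].

> Is there, for each surface $\Sigma$, a number $q(\Sigma)$ such that every graph on $\Sigma$ becomes 4-colourable after deleting at most $q(\Sigma)$ vertices?

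Kawarabayashi and Thomassen [12] extended Grötzsch's theorem and the 5-list-colour theorem to all surfaces in this way, and left the 4CT open. Nakamoto and Ozeki [15] showed that locally planar $n$-vertex graphs have 5-colourings with one class of size at most $\varepsilon n$. To my knowledge, the best general bound was the $O(\sqrt{gn})$ given by planarizing sets [4], and no bound independent of $n$ was known on any surface but the sphere.

**Edge colourings.** Grünbaum conjectured that the dual of every simple triangulation of an orientable surface is 3-edge-colourable. Inoue, Kawarabayashi, Miyashita, Mohar and Sonobe classified the snarks on the projective plane [6] and on the torus [7], proving the toroidal case. The conjecture fails in orientable genus at least five (Kochol [13]) and in genus three and four (Ulrigg [21]). Robertson's conjecture that large face-width suffices on each surface is open; see [7].

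We prove a form of the 4CT on all surfaces, in both settings. Throughout, $O(\cdot)$ hides only absolute constants.

**Theorem 1.** *Every graph of Euler genus $g$ has a set of $O(g)$ vertices whose deletion leaves a 4-colourable graph.*

**Theorem 2.** *Every simple bridgeless cubic graph of Euler genus $g$ has a set of $O(g)$ edges whose deletion leaves a 3-edge-colourable graph.*

Taking $g$ disjoint copies of $K_5$, or of the Petersen graph, shows that the order $g$ is best possible. Both theorems follow from one statement. Colour the corners of each face of a triangulation with three distinct colours out of four. Call an edge a *seam* if its two faces disagree on the colour of one of its ends.

**Theorem 3.** *Every loopless triangulation of a surface of Euler genus $g$ has such a colouring with $O(g)$ seams.*

There is also a consequence for arbitrary graphs.

**Corollary 4.** *For every $k$ there is $f(k)$ such that every graph has either $k$ vertex-disjoint nonplanar subgraphs, or a set of at most $f(k)$ vertices whose deletion leaves a 4-colourable graph.*

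The constants are very large, and we do not settle Robertson's conjecture. The proof uses no new computation, but it relies on computer-assisted theorems stated in Section 2. The main one is the recent theorem of Inoue, Kawarabayashi, Miyashita, Mohar, Thomassen and Thorup [8] on linearly many reducible configurations.

**Outline.** The usual proof of the 4CT deletes a configuration and retriangulates the hole. Later reductions then depend on edges that are not in the original graph. We avoid this by filling holes with temporary vertices, which impose no constraints. After a separate treatment of quadrilateral holes, we can dismantle one fixed graph into bounded pieces, each reducible in the subgraph that remains (Sections 4–6).

We then restore the pieces in reverse order, giving up on those that cannot be coloured (Section 7). If we gave up on too many, random Kempe changes would rescue one of them, because Kempe chains can cross at no more than $g$ holes at a time (Section 3).

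## 2. Conventions and cited results

Graphs are finite and loopless, but may have parallel edges. A *colouring* is a proper vertex colouring with colours $1,2,3,4$. A *pairing* splits the four colours into two pairs. Its *Kempe chains* are the components of the two subgraphs induced by these pairs. A *Kempe change* exchanges the two colours on some of the chains of one pairing.

### Ribbon graphs

An embedded graph $H$ determines a ribbon graph, by thickening vertices to discs and edges to bands. A *dart* is an end of an edge. A *corner* is the gap between consecutive darts at a vertex; an isolated vertex has one corner. Each of the two *sides* of an edge joins two corners.

A *corner colouring* gives each corner one of the four colours, so that corners joined by a side differ. An edge is a *seam* if the two corners beside one of its darts differ. For triangulations this agrees with Section 1.

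If $H$ is connected, capping the boundary components of its ribbon graph gives a closed surface $S(H)$, of Euler genus $\gamma(H)$. The caps are the *ribbon faces*. For a graph embedded in a surface of Euler genus $g$, the values of $\gamma$ on its components sum to at most $g$. Put
$$\Phi(H)=\sum_{H'\text{ a component of }H}\max\{2\gamma(H')-1,\,0\}.$$

Cutting a surface of Euler genus $g$ along a noncontractible simple closed curve, and capping, gives either one surface of smaller Euler genus or two of positive Euler genera summing to $g$. In both cases the new genera $g_i$ satisfy
$$\sum_i\max\{2g_i-1,\,0\}\le 2g-2. \tag{1}$$

On a surface other than the sphere, a contractible cycle bounds a unique disc, its *inside*.

### Discs and configurations

A *triangulated disc* has triangular inner faces and is bounded by a cycle. The length of this cycle, at least 2, is its *perimeter*. A *chord* is a non-boundary edge with both ends on the boundary.

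A *disc in* a triangulation $T$ is a triangulated disc obtained by taking some faces of $T$ and gluing them along some of their common edges. Different boundary vertices or boundary edges of the disc may coincide in $T$. An interior vertex has exactly the same incident edges and faces in the disc as in $T$.

A cycle in a triangulated disc is *obstructing* if it has length at most 4 and a vertex inside, or length 5 and at least two vertices inside. In particular, every 2-cycle is obstructing. In a triangulated sphere, the same condition is required on both sides.

We need only two facts about the configurations of [8]. The *free completion* of a configuration is a chordless triangulated disc whose interior vertices are those of the configuration. If the configuration is induced in $T$, its free completion is a disc in $T$.

Let $R$ be the boundary of the free completion. A colouring $w$ of $R$ is *0-extendible* if it extends to the disc. It is *$i$-extendible* if it is $(i-1)$-extendible, or if the following holds: for every plane graph with facial cycle $R$, and every colouring of it extending $w$, some Kempe change makes the colouring of $R$ $(i-1)$-extendible. The configuration is *D-reducible* if every colouring of $R$ is $i$-extendible for some $i$.

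### Cited results

Besides the 4CT, we use the following.

**(E1)** ([8]; restated as [9, Theorem 3].) There are a finite set $\mathcal D$ of D-reducible configurations and constants $c>0$ and $n_0$ with this property. Every simple triangulation of the sphere with $n\ge n_0$ vertices contains either at least $cn$ vertex-disjoint induced configurations from $\mathcal D$, or at least $cn$ vertex-disjoint obstructing cycles.

**(E2)** ([6].) Every cyclically 4-edge-connected cubic graph that embeds in the projective plane is 3-edge-colourable, except the Petersen graph.

**(E3)** For every $\varepsilon>0$ there is $M\ge1$ such that every graph with $n\ge Mg$ vertices on a surface of Euler genus $g$ has a set of at most $\varepsilon n$ vertices whose deletion leaves components with at most $M$ vertices each. This combines planarizing sets of size $O(\sqrt{gn})$ [4] with the planar case [14].

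**(E4)** ([10]; used only for Theorem 2.) Every 2-connected cubic graph that becomes planar after deleting one vertex is 3-edge-colourable.

## 3. Kempe changes at many holes

A *word* assigns a colour to each of $L$ cyclically ordered positions. Consecutive colours may be equal.

Let $\theta$ be a pairing. A *$\theta$-pattern* for a word is a partition of the positions such that:

- the colours on each part lie in one pair of $\theta$, called the *type* of the part;
- no two parts of different types interlace in the cyclic order.

A *switch* exchanges the two colours of the type on each of some chosen parts, possibly none.

Suppose a set $\mathcal G$ of *good* words is given. Put $\mathcal G_0=\mathcal G$. Let $\mathcal G_{r+1}$ consist of the words $w$ for which there is a pairing $\theta$ such that every $\theta$-pattern for $w$ has a switch taking $w$ into $\mathcal G_r$. These sets increase with $r$.

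A word is *winning* if it lies in some $\mathcal G_r$, equivalently in $\mathcal G_{4^L}$. Otherwise it is *losing*. For a losing word, every pairing has a pattern all of whose switches give losing words.

**Lemma 5.** *Let $\rho$ be a map between cyclically ordered sets of positions that weakly preserves the cyclic order. Suppose $w\circ\rho\in\mathcal G'$ whenever $w\in\mathcal G$. If $w$ is winning for $\mathcal G$, then $w\circ\rho$ is winning for $\mathcal G'$.*

*Proof.* We show by induction that $w\in\mathcal G_r$ implies $w\circ\rho\in\mathcal G'_r$. Let $\theta$ witness $w\in\mathcal G_{r+1}$, and let $\pi'$ be a $\theta$-pattern for $w\circ\rho$. Take the images of its parts, merge those that intersect, and make all other positions singletons. Call the resulting partition $\pi$.

Place the positions of $w$ on a circle. Images of different types have disjoint convex hulls, and each merged part lies in a connected union of hulls of one type. Hence $\pi$ is a $\theta$-pattern. Some switch of $\pi$ takes $w$ into $\mathcal G_r$. It pulls back to a switch of $\pi'$ that takes $w\circ\rho$ into $\mathcal G'_r$. ∎

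The next lemma limits the number of holes that can resist colouring. The use of random Kempe changes to treat many holes at once comes from the planar algorithm in [8].

**Lemma 6.** *For every $b$ there is $C_b$ with the following property. Let $\Gamma$ be a 4-colourable graph on a surface of Euler genus $g$. Let $x_1,\dots,x_t$ be further points, each joined to $\Gamma$ by at most $b$ edges, called its legs, with everything drawn without crossings. For each $j$, fix a set of good words on the legs of $x_j$.*

*A colouring $\varphi$ of $\Gamma$ gives a word $w_j(\varphi)$, by reading the colours at the ends of these legs. Suppose that $w_j(\varphi)$ is winning but not good, for every $j$ and every $\varphi$. Then $t\le C_b\,g$.*

*Proof.* Fix a colouring and a pairing, say $12|34$. Call $j$ *crossed* if $x_j$ has four legs in cyclic order such that the first and third end in one 12-chain, and the second and fourth end in one 34-chain.

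For each crossed $j$, these legs and chains give two cycles $Y_j,Z_j$ through $x_j$. The other vertices of $Y_j$ have colours $1,2$, and those of $Z_j$ have colours $3,4$. So $Y_j$ and $Z_j$ meet only at $x_j$, where they cross, and $Y_i\cap Z_j=\emptyset$ for $i\ne j$. The matrix of mod 2 intersection numbers $Y_i\cdot Z_j$ is therefore the identity. The first homology of the surface over $\mathbb F_2$ has dimension $g$, so at most $g$ indices are crossed.

Let $N_r$ be the maximum, over all $\varphi$, of the number of $j$ for which $w_j(\varphi)$ lies in the corresponding set $\mathcal G_r$. Then $N_0=0$ and $N_{4^b}=t$.

Choose $\varphi$ attaining $N_{r+1}$. One pairing $\theta$ witnesses membership in $\mathcal G_{r+1}$ for at least $N_{r+1}/3$ indices. For all but at most $g$ of them, the Kempe chains partition the legs into a $\theta$-pattern. Exchange the colours on every chain of $\theta$ independently with probability $1/2$. Each of these words enters $\mathcal G_r$ with probability at least $2^{-b}$. Hence
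$$N_r\ \ge\ 2^{-b}\left(N_{r+1}/3-g\right).$$
Iterating $4^b$ times proves the lemma. ∎

## 4. Reducible discs

Let $P$ be a graph drawn in a closed disc. A word on its boundary vertices is *good for $P$* if the interior vertices can be coloured so that every edge with an interior end is properly coloured. Being good, and hence being winning, is invariant under permuting the colours.

A triangulated disc is *reducible* if it is chordless, it has an interior vertex, and every proper colouring of its boundary cycle is winning.

**Lemma 7.** *The free completion of a D-reducible configuration is reducible.*

*Proof.* We show by induction on $i$ that every $i$-extendible colouring $w$ of the boundary $R$ is winning. The case $i=0$ is immediate. Suppose that $i>0$ and $w$ is losing. For each pairing $\theta$, choose a pattern $\pi_\theta$ all of whose switches are losing.

Draw $R$ as a circle. For each $\theta$, join every two positions in the same part of $\pi_\theta$ by a segment, labelled with the type of that part. Segments with complementary labels are disjoint. Perturb the segments into general position, keeping this property.

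At each crossing, place a vertex whose colour belongs to both labels. Subdivide each resulting edge so that the two colours of its label alternate along it. We obtain a coloured plane graph with facial cycle $R$, in which each part of each $\pi_\theta$ lies in one Kempe chain of $\theta$.

Some Kempe change makes $R$ $(i-1)$-extendible, hence winning. But this change acts on $R$ as a switch of some $\pi_\theta$, a contradiction. ∎

The next lemma records the classical failure of Kempe's argument.

**Lemma 8.** *A wheel with at least five spokes is not reducible.*

*Proof.* The good words are those using at most three colours. With five spokes, number the positions $0,\dots,4$. Up to symmetry, the only proper boundary colouring using four colours is $(3,1,4,1,2)$. Use these patterns:

- for $13|24$, the parts $\{0,1\},\{3\},\{2,4\}$;
- for $12|34$, the parts $\{3,4\},\{1\},\{0,2\}$;
- for $14|23$, the parts $\{1,2,3\},\{4,0\}$.

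Every switch again gives a proper colouring using four colours. So all such colourings are losing.

With more spokes, extend this word from five consecutive positions to a proper colouring of the boundary. The extension is losing by Lemma 5. ∎

The following two lemmas adapt Birkhoff's arguments [3].

**Lemma 9.** *If $P$ has at most four boundary vertices, every word is winning for $P$.*

*Proof.* Delete all edges between boundary vertices. Suppose we add edges and identifications of boundary vertices outside the disc, preserving planarity and creating no loop. By the 4CT, some good word satisfies the conditions so imposed.

If $w$ has length at most three, or has two equal consecutive letters, then all its equalities and inequalities can be imposed in this way. So $w$ is good.

Otherwise $w=(w_0,w_1,w_2,w_3)$ properly colours a 4-cycle. Take a pairing with $w_0,w_2$ in one pair and $w_1,w_3$ in the other. Suppose $w$ is losing, and choose a pattern all of whose switches are losing. Position 2 or position 3 is a singleton part; by symmetry, say position 2.

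Up to permuting colours, $w$ and its switch at position 2 are the only proper colourings of the 4-cycle in which positions 1 and 3 have the same relation, equal or unequal, as in $w$. The 4-cycle and that relation can be imposed outside the disc. So one of the two words is good, a contradiction. ∎

**Lemma 10.** *Let $D$ be a chordless triangulated disc of perimeter 5, with at least two interior vertices and no obstructing cycle of length at most 4. Then $D$ is reducible.*

*Proof.* Let the boundary be $v_0\dots v_4$, with indices modulo 5. Up to permuting colours, it has ten proper colourings:

- $\alpha_i$ uses three colours, and the colour of $v_i$ occurs only once;
- $\beta_i$ uses four colours, and $v_{i-1},v_{i+1}$ have the same colour.

We claim that each of the following sets contains a good colouring:

(a) $\{\alpha_0,\dots,\alpha_4\}$;

(b) $\{\beta_i,\alpha_{i+2},\alpha_{i-2}\}$, for each $i$;

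(c) $\{\alpha_i,\beta_i,\beta_{i+2},\beta_{i-2}\}$, for each $i$;

(d) $\{\beta_0,\dots,\beta_4\}$.

The first three follow from the 4CT. For (a), add a vertex adjacent to the whole boundary. For (b), identify $v_{i-1}$ with $v_{i+1}$. For (c), join $v_i$ to $v_{i+2}$ and $v_{i-2}$.

For (d), attach the Möbius band formed by the five triangles $v_iv_{i+1}v_{i+3}$. This adds the five diagonals of the boundary, and gives a simple triangulation of the projective plane with at least 12 faces. The mod 2 boundary of any set of faces contains an even number of diagonals. If it has between one and three edges, it is therefore a triangle of $D$ or a triangle with two diagonals. In either case it bounds a single face.

The dual cubic graph is thus cyclically 4-edge-connected, and by (E2) it is 3-edge-colourable. Identify the four colours with $\mathbb F_2^2$, and the three edge colours with its nonzero elements. On the disc $D$, the edge colours are then the differences of a vertex colouring. If this colouring used only three colours on the boundary, we could replace $D$ by a wheel. That would 3-edge-colour the dual of $K_6$ in the projective plane, which is the Petersen graph. This proves (d).

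Now apply the pairing $13|24$ to $\alpha_0=(3,1,2,1,2)$ and $\beta_2=(3,1,4,1,2)$. In every pattern, position 2 or position 3 is a singleton. Switching position 2 interchanges $\alpha_0$ and $\beta_2$. Switching position 3 gives $\alpha_1$ and $\beta_4$, respectively. By symmetry, for $s=\pm1$:

1. If $\alpha_i$ is losing, so is $\alpha_{i+s}$ or $\beta_{i+2s}$.
2. If $\beta_i$ is losing, so is $\alpha_{i-2s}$ or $\beta_{i+2s}$.

Suppose some proper colouring is losing. By rule 2 and (d), some $\alpha_i$ is losing. By (a), we may assume that $\alpha_0$ is losing and $\alpha_1$ is not. Rule 1 makes $\beta_2$ losing, so $\alpha_4$ is good by (b). The rules with $s=-1$ now make $\beta_3$ and $\beta_0$ losing. This contradicts (c) with $i=0$. ∎

**Lemma 11.** *There are constants $a,b$ such that the following holds. If a triangulated disc $D$ of perimeter $\ell$ has an obstructing cycle, or has more than $a\ell$ interior vertices, then there is a reducible disc in $D$ with at most $b$ edges.*

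*Proof.* Choose an integer $a\ge\max\{n_0,2/c\}$. If $D$ has an obstructing cycle, replace $D$ by the disc inside such a cycle with the fewest faces, and let $\ell$ be its perimeter. We may thus assume that no cycle other than the boundary is obstructing.

Suppose $D$ has more than $a\ell$ interior vertices. Then $\ell\ge3$, since for $\ell=2$, removing a face at a boundary edge would leave an obstructing triangle. So $D$ is simple. Add a vertex adjacent to the whole boundary, and apply (E1). It gives more than $2\ell\ge\ell+1$ disjoint configurations or disjoint obstructing cycles. One of them uses only interior vertices of $D$, so it must be a configuration. Its free completion is a disc in $D$. This disc is reducible by Lemma 7, and has bounded size because $\mathcal D$ is finite.

Otherwise the boundary of $D$ is obstructing, and $D$ has at most $5a$ interior vertices. A chord would give a smaller obstructing cycle. So $D$ itself is reducible, by Lemma 9 or Lemma 10. ∎

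Fix these constants, enlarging $b$ so that $b\ge3(8a+4)$.

## 5. Removable sets

Let $H$ be a ribbon graph and let $K\subseteq V(H)$ be nonempty. The *pieces* of $K$ are the vertex sets of the components of $H[K]$. The *legs* of a piece $Q$ are the edges from $Q$ to $H-K$. Contracting a fixed spanning tree of $H[Q]$ orders the legs cyclically.

A word on the legs is *good for $Q$* if $H[Q]$ has a colouring in which the inner end of each leg avoids the letter of that leg. Each leg ends in a corner of $H-K$. So every corner colouring of $H-K$ gives a word on the legs of $Q$.

We call $K$ *removable in $H$* if each piece $Q$ satisfies one of these conditions:

- $H[Q]$ is a planar component of $H$;
- at most $b$ edges of $H$ meet $Q$, and every corner colouring of $H-K$ gives a winning word for $Q$.

A *stellation* of a connected ribbon graph $H$ with at least one edge is a triangulation of $S(H)$ obtained as follows. Put a new vertex, called a *dummy*, in every non-triangular face, and optionally in some triangular faces. Join each dummy to all corners of its face. The vertices of $H$ are called *real*. No two dummies are adjacent.

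**Lemma 12.** *Let $D$ be a disc of perimeter $\ell$ in a stellation of a component of $H$. Suppose every interior dummy of $D$ has degree at least 5. If $\ell=2$, or $D$ has more than $a\ell$ interior vertices, then some set of real interior vertices of $D$ is removable in $H$.*

*Proof.* Let $D'$ be the reducible disc given by Lemma 11, and let $K$ be its set of real interior vertices. Suppose $K$ is empty. Then an interior dummy has all its neighbours on the boundary. Since $D'$ is chordless, it is a wheel, contrary to Lemma 8. So $K\neq\emptyset$.

Take a corner colouring of $H-K$. At a real boundary vertex of $D'$, every non-boundary edge of $D'$ leads to $K$ or to a dummy. Hence the faces of $D'$ at this vertex lie in a single corner of $H-K$. Give the vertex the colour of that corner.

A boundary edge between two real vertices is an edge of $H-K$, and one of its sides joins the two corners just used. So its ends receive different colours. Colour the boundary dummies greedily. The result is a proper colouring $w$ of the boundary cycle, which is winning for $D'$.

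Let $Q$ be a piece of $K$. All edges of $H$ meeting $Q$ lie in $D'$, so there are at most $b$ of them. Let $\rho$ send each leg of $Q$ to its end on the boundary of $D'$. By planarity, $\rho$ weakly preserves the cyclic order. Words good for $D'$ pull back to words good for $Q$. By Lemma 5, $w\circ\rho$ is winning, and this is the word given by the corner colouring. ∎

In a graph without removable sets, Lemma 12 is a linear isoperimetric inequality. We use it in the spirit of Postle and Thomas [16].

**Lemma 13.** *There is a constant $C_1$ with the following property. Let $H$ be a connected ribbon graph with $\gamma=\gamma(H)\ge1$. Suppose that every ribbon face has length 3 or at least 5, and that $H$ has no removable set. Then some nonempty $Y\subseteq V(H)$ meets at most $C_1\bigl(\Phi(H)-\Phi(H-Y)\bigr)$ edges.*

*Proof.* Let $T$ be the stellation with dummies only in non-triangular faces, and let $n=|V(T)|$. By Lemma 12, $T$ has no contractible 2-cycle, and a disc in $T$ of perimeter $\ell$ has at most $a\ell$ interior vertices.

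Put $\varepsilon=1/(4+24a)$, and take $M$ from (E3). The graph $T$ has $3(n+\gamma-2)$ edges. If $n\le\max\{M,12a\}\gamma$, then $Y=V(H)$ works. Assume $n$ is larger.

Let $X$ consist of the set given by (E3) and all vertices of degree greater than $12/\varepsilon$. Then $|X|\le2\varepsilon n$, and each component of $T-X$ meets at most $12M/\varepsilon$ edges of $T$.

Suppose some component contains a noncontractible cycle. Let $Y$ be the set of real vertices on this cycle. The cycle is disjoint from $H-Y$, so $\Phi(H-Y)\le\Phi(H)-1$ by (1). Thus $Y$ works.

It remains to rule out the case in which all cycles of $T-X$ are contractible. For the vertex set $Q$ of a component of $T-X$, let $\ell_Q$ be the number of faces with exactly one vertex in $Q$. We claim that
$$|Q|\le a\,\ell_Q. \tag{2}$$

Let $N$ be a regular neighbourhood of the subcomplex spanned by $Q$. Every closed curve in $N$ is contractible in $S(H)$, so each boundary circle of $N$ bounds a disc. If none of these discs contained $N$, then $S(H)$ would be the union of $N$ and the discs, and would be simply connected. Hence some boundary circle $\lambda$ bounds a disc $\Delta\supseteq N$.

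Take the faces meeting $\Delta$, and glue them along the edges meeting $\Delta$. The unglued edges are the edges with both ends in $X$ of the faces crossed by $\lambda$. There is at least one, since otherwise the other side of $\lambda$ would be a disc around a single vertex, and $S(H)$ would be a sphere. We obtain a disc in $T$ of perimeter at most $\ell_Q$, with $Q$ in its interior. This proves (2).

Since $T[X]$ has no contractible 2-cycle, Euler's formula gives $|E(T[X])|\le3(|X|+\gamma)$. Every face counted by some $\ell_Q$ contains an edge of $T[X]$, so $\sum_Q\ell_Q\le6(|X|+\gamma)$. Therefore
$$n\le|X|+6a(|X|+\gamma)\le n/2+6a\gamma.$$
This contradicts $n>12a\gamma$. ∎

## 6. Dismantling a graph

Call a simple graph $G$ on a surface $\Sigma$ of Euler genus $g\ge1$ *tidy* if:

- every face is a disc bounded by a cycle of length 3 or 4;
- every noncontractible cycle has length at least 9;
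- no cycle of length at most 4 has a vertex inside.

Faces of length 4 are called *quadrilaterals*. They need special care, because a dummy of degree 4 forms a reducible disc with no real interior vertex.

**Proposition 14.** *Let $G$ be tidy. There are a graph $G^+$, obtained by adding one diagonal to each of some quadrilaterals, and a partition $K_1,\dots,K_m$ of $V(G)$, with the following properties. Put $H_i=G^+[K_i\cup\dots\cup K_m]$. Each $K_i$ is either removable in $H_i$ or declared exceptional, and*
$$\sum_{K_i\text{ exceptional}}\bigl|\{e\in E(H_i): e\text{ meets }K_i\}\bigr|\le2C_1g.$$

*Proof.* We begin with two observations.

*(i) Adding at most one diagonal to each quadrilateral keeps $G$ simple.* Otherwise, two opposite vertices of a quadrilateral are joined in $G$ by a third path of length at most 2. The three paths form a theta graph whose cycles have length at most 4. One cycle bounds the quadrilateral. The other two bound discs with no vertex inside, so all three discs are faces of the theta graph. Then $\Sigma$ is a sphere, a contradiction.

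*(ii) Let $H$ be an induced subgraph of $G$. Form $H^+$ by adding diagonals to some quadrilaterals of $G$ whose four vertices lie in $H$. If the inside of a 4-cycle $Z$ is a face of $H^+$, then it is a quadrilateral of $G$.* Both faces beside an added diagonal are triangles, so $Z$ lies in $G$. No vertex of $G$ is inside $Z$, by tidiness. No edge of $G$ is inside $Z$, since $H$ is induced.

We now delete the sets $K_i$ one at a time, adding diagonals as we go.

**Phase 1.** Let $H$ be an induced subgraph of $G$, initially $G$ itself. A *pocket* of $H$ is a closed disc in $\Sigma$ that has a vertex of $H$ in its interior, and whose boundary meets $H$ only in vertices, at most four of them.

Suppose $H$ has a pocket. Choose one, $\Delta$, with the fewest interior vertices, and subject to that the fewest edges. Let $U$ be its set of interior vertices. No edge in $\Delta$ joins two boundary vertices, since cutting along it would give a smaller pocket.

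To every quadrilateral of $G$ that lies in $\Delta$ and has all its vertices in $H$, add a diagonal with an end in $U$. Call the result $H^+$. We show that all of $U$ can be deleted by successively deleting removable sets.

Let $H'$ be obtained from $H^+$ by deleting a proper subset of $U$. Let $P$ be a component of $H'\cap\Delta$ that meets $U$, and put $K=V(P)\cap U$. There are three cases.

*Case 1: $P$ does not meet $\partial\Delta$.* Then $P$ is a planar component of $H'$, so $K$ is removable.

*Case 2: $P$ meets $\partial\Delta$ and $|K|\le8a$.* At most $3(8a+4)\le b$ edges meet $K$. At each boundary vertex, all edges of $P$ lie in one corner of $H'-K$. A corner colouring of $H'-K$ thus gives a word on the boundary vertices of $P$, which is winning by Lemma 9. Applying Lemma 5 to each piece shows that $K$ is removable.

*Case 3: $P$ meets $\partial\Delta$ and $|K|>8a$.* The boundary vertices of $P$ divide $\partial\Delta$ into at most four arcs. Since $P$ is connected, these arcs lie on different regions of $\Delta\setminus P$. Call the remaining regions *inner*.

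No inner region is bounded by a 4-cycle $Z$. A vertex of $H$ inside $Z$ would give a pocket of $H$ whose interior vertices lie in $U\setminus K$, contrary to minimality. A chord of $Z$ in $H^+$ drawn inside $Z$ would belong to $P$. So $Z$ would bound a face of $H^+$. By (ii), this is a quadrilateral of $G$, and it would have received a diagonal. Since $P$ is simple, every inner region therefore has length 3 or at least 5.

Put a dummy at the middle of each boundary arc and in each non-triangular inner region. Join each dummy to the corners of its region, using the halves of the arcs as boundary edges. This gives a triangulated disc of perimeter at most 8, with more than $8a$ interior vertices.

The inner regions of $P$ correspond to ribbon faces of $H'$, and its other regions run along segments of other ribbon faces. So this is a disc in a stellation of a component of $H'$. Lemma 12 gives a removable subset of $K$.

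Once $U$ is deleted, the added diagonals have disappeared, and the induced subgraph $H-U$ of $G$ remains. Repeat until there is no pocket.

**Phase 2.** Now $H$ has no pocket. Form $H^+$ by adding a diagonal to every quadrilateral of $G$ whose vertices all lie in $H$.

Every 4-cycle of $H^+$ is homotopic to a closed walk of length at most 8 in $G$, and so is contractible. It has no vertex of $H$ inside, because there is no pocket. By (ii), its inside consists of two triangles sharing a chord.

Let $H'$ be a connected induced subgraph of $H^+$. Suppose it has a ribbon face of length at most 4 that is not a triangle. If the facial walk is not a cycle, then $H'$, being simple, is a path with at most three vertices. If the walk is a 4-cycle, it runs along the side opposite the chord, so $H'$ consists of just this cycle and its chord. In both cases $\gamma(H')=0$.

Thus each component of an induced subgraph of $H^+$ is planar, or has a removable set, or satisfies the hypotheses of Lemma 13. Delete removable sets whenever possible. Otherwise delete a set $Y$ given by Lemma 13, and declare it exceptional. The potential $\Phi$ starts at no more than $2g$ and never increases. This gives the required bound on exceptional sets.

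Finally, let $G^+$ be $G$ together with all diagonals ever added. Each quadrilateral receives at most one, since in Phase 1 it then loses a vertex. The graph $H_i$ differs from the graph from which $K_i$ was deleted only by diagonals added later. These lie in quadrilaterals whose four vertices belong to $H_i-K_i$. They affect neither the edges meeting $K_i$ nor the corners in which its legs end. Hence each non-exceptional $K_i$ is removable in $H_i$. ∎

## 7. Proof of Theorem 3

Let $B$ be a set of darts of an embedded graph $H$. Cut the disc of each vertex along the radii leading to its darts in $B$. Call the resulting regions *sectors*. A vertex with at most one dart in $B$ has one sector.

The *split graph* $H^B$ has a vertex in each sector. Along each side of each edge of $H$ it has an edge, joining the sectors at the ends of that side. It is drawn without crossings on the same surface as $H$. Its colourings are exactly the corner colourings of $H$ in which the two corners beside every dart outside $B$ agree.

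**Proposition 15.** *A tidy graph $G$ on a surface of Euler genus $g$ has a corner colouring with $O(g)$ seams.*

*Proof.* Apply Proposition 14. In the list $K_1,\dots,K_m$, replace each non-exceptional set by its pieces, listed consecutively. Call the new list $Q_1,\dots,Q_p$. Put $F_j=G^+[Q_j\cup\dots\cup Q_p]$, and let $B_j$ be the set of darts of $F_j$ at vertices of $Q_j$.

For $J\subseteq\{1,\dots,p\}$, put $B=\bigcup_{j\in J}B_j$ and $\Gamma=(G^+)^B$. Let $\Gamma_j$ be the subgraph of $\Gamma$ induced by the sectors of the vertices of $F_j$. It depends only on $J\cap\{j,\dots,p\}$.

We choose $J$ by considering $j=p,p-1,\dots,1$ in turn. Leave $j$ out of $J$ if $Q_j$ is not exceptional and leaving it out makes $\Gamma_j$ 4-colourable. Otherwise put $j$ in $J$. In the second case each sector of a vertex of $Q_j$ has degree at most 2 in $\Gamma_j$. By downward induction, every $\Gamma_j$ is 4-colourable, including $\Gamma=\Gamma_1$.

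Call $j$ *stuck* if $j\in J$ and $Q_j$ is not exceptional. We bound the number of stuck indices using Lemma 6.

Let $j$ be stuck, with $Q_j$ a piece of $K_i$. By the 4CT, $Q_j$ does not induce a planar component of $H_i$. So it satisfies the second condition in the definition of a removable set.

Draw the spanning tree and the legs of $Q_j$ along the radii and the centre lines of the bands. Their darts at $Q_j$ all belong to $B$, so this drawing runs between the sectors and avoids $\Gamma$. The outer dart of a leg does not belong to $B$, because its edge leads to an earlier set in the list. We may therefore continue the leg to the vertex of the sector containing that dart. Contract the tree to a point $x_j$. These drawings, for all stuck $j$, cross neither each other nor $\Gamma$.

Now let $\varphi$ be any colouring of $\Gamma$. Every dart of $B$ at a vertex of $H_i-K_i$ is a dart of $H_i-K_i$. Hence each corner of $H_i-K_i$ lies in one sector, and $\varphi$ gives a corner colouring of $H_i-K_i$. By removability, the word at $x_j$ is winning.

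This word is not good. If it were, the restriction of $\varphi$ to $\Gamma_{j+1}$ would extend to the unsplit set $Q_j$, and we would have left $j$ out of $J$.

By Lemma 6, at most $C_b\,g$ indices are stuck. Consequently at most $(2C_1+bC_b)g$ edges have a dart in $B$. A colouring of $\Gamma$ is thus a corner colouring of $G^+$ with $O(g)$ seams.

Finally, delete the added diagonals. If a diagonal is not a seam, the corners that merge already agree. If it is a seam, colour the four corners of its quadrilateral properly in any way, creating at most four seams. ∎

**Proof of Theorem 3.** We prove the bound $C\max\{2g-1,0\}$ by induction on $g$, for a sufficiently large absolute constant $C\ge8$. For $g=0$ this is the 4CT. Let $G$ be a triangulation with $g\ge1$.

*Short noncontractible cycles.* Suppose $G$ has a noncontractible cycle of length at most 8. Cut along it, and cap each new boundary by a vertex joined to all its vertices. Apply induction to the resulting triangulations, and restrict the corner colourings to the faces of $G$. By (1), there are at most $C(2g-2)+8$ seams. So we may assume that $G$ has no such cycle.

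*Parallel edges.* Suppose two edges form a 2-cycle, which is now contractible. Delete its inside and merge the two edges. Given a corner colouring of the smaller triangulation, use the 4CT to colour the deleted disc in agreement with the face outside one of the two edges. This does not increase the number of seams. So we may assume that $G$ is simple.

*Separating triangles and 4-cycles.* Repeatedly delete all vertices inside a cycle of length at most 4, until no such vertices remain. The resulting induced subgraph $G_1$ is tidy. By Proposition 15, it has a corner colouring with $s=O(g)$ seams. Let $B$ be the set of darts of these seams. Then $G_1^B$ is 4-colourable, and each face of $G_1$ has a copy in $G_1^B$, bounded by the corresponding sides.

Restore the vertices and edges of $G$ in a maximal collection of these faces, subject to the graph remaining 4-colourable. Call the result $\Gamma$.

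In each unrestored face, put a point joined to its three or four corners. Call a word good if it extends to the part of $G$ inside that face. Every word is winning by Lemma 9. By maximality, no colouring of $\Gamma$ gives a good word. Lemma 6 shows that at most $C_4\,g$ faces are unrestored.

Colour $\Gamma$, and colour the disc of $G$ in each unrestored face independently, using the 4CT. This gives a corner colouring of $G$ with at most $s+4C_4\,g$ seams. That bound does not depend on $C$, so it is at most $C(2g-1)$ when $C$ is large enough. ∎

## 8. The remaining proofs

**Proof of Theorem 1.** For each component $H$ with at least one edge, apply Theorem 3 to a stellation of $H$. Delete the real ends of all seams. At each remaining real vertex all corners agree, and these colours form a proper colouring. The number of deleted vertices is $O\bigl(\sum_H\gamma(H)\bigr)=O(g)$. ∎

**Proof of Theorem 2.** We may assume that the cubic graph $G$ is connected. Call an edge of a ribbon graph *singular* if both its sides lie on the same ribbon face.

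First suppose that $G$ has no singular edge; in this paragraph parallel edges are allowed. Its dual is a loopless triangulation. Apply Theorem 3 with colour set $\mathbb F_2^2$, and label each non-seam edge by the sum of the colours at its ends. The labels are nonzero, and are distinct on each face. So deleting the $O(g)$ edges dual to seams leaves a 3-edge-colourable graph.

In general, repeatedly delete a singular edge that is not a bridge. Each deletion lowers $\gamma$, so the number $d$ of deletions is at most $g$. Then delete all bridges, and call the resulting components *cells*. Each cell is a single vertex or is 2-edge-connected. No cell has a singular edge, because deleting a bridge only splits a ribbon face.

The bridges join the cells in a tree. Hence 3-edge-colourings of subgraphs of the cells can be combined, and extended to the bridges, by permuting colours in each cell. It suffices to treat the cells separately.

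For a cell $P$, put $k(P)=\sum_{v\in V(P)}(3-\deg_P v)$. We may assume $P\neq G$. Since $G$ is connected and bridgeless, $k(P)\ge2$. Counting the ends of the deleted edges gives
$$\sum_P\bigl(k(P)-2\bigr)=2d-2\le2g.$$

Suppose $k(P)=2$ and $\gamma(P)=0$. Then $P$ is 2-connected and planar, with exactly two vertices $x,y$ of degree 2. The cubic graph $P+xy$ becomes planar on deleting $x$, so it is 3-edge-colourable by (E4). If $x$ and $y$ are already adjacent, $P+xy$ is planar and the 4CT suffices. These cells need no deletions.

There are at most $3g$ other cells, and their values of $k$ sum to at most $8g$. A single vertex or a cycle is 3-edge-colourable. In any other such cell $P$, suppress the vertices of degree 2 and apply the first case. Then also delete the edges of $P$ at the suppressed vertices. This costs $O(\gamma(P))+2k(P)$ edges. The total, including the first $d$ deletions, is $O(g)$. ∎

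**Proof of Corollary 4.** Robertson and Seymour [18, 1.2] proved the following. If a graph has no $k$ vertex-disjoint nonplanar subgraphs, then deleting a set of vertices, of size bounded in terms of $k$, leaves a graph drawn on a possibly disconnected surface with at most $k-1$ handles and crosscaps in total. Apply Theorem 1 on each component of that surface. ∎
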